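\documentclass[english]{article}
\usepackage{amssymb,amsmath,babel}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{teo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{os}[lem]{Remark}
\newcommand{\qed}{\hfill$\square$\par\medbreak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\begin{document}

\title{Calder\'on-Zygmund inequalities with arbitrary weights in $L^p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all Radon measures $\mu$ on $\R^N$ such that $\|D^2u\|_{L^p(\mu)}\le C\|\Delta u\|_{L^p(\mu)}$ for every test function $u$, $1<p<\infty$. They are products of a Muckenhoupt weight and an explicit factor with finitely many zeros, subject to a growth condition and to the solvability of an interpolation problem for harmonic polynomials. We obtain the corresponding characterization for all non-cancelling homogeneous elliptic systems with constant coefficients.
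\end{abstract}

\section{Introduction}

This paper is concerned with the a-priori estimate
\begin{equation}\label{lap}
\int_{\R^N}|D^2u|^p\,d\mu\le C\int_{\R^N}|\Delta u|^p\,d\mu,\qquad u\in C_c^\infty(\R^N),
\end{equation}
where $N\ge2$ and $1<p<\infty$, and with the problem of finding all Radon measures $\mu$ for which it is true.

By the theorem of Coifman and Fefferman \cite{CF}, (\ref{lap}) holds for the weights of the Muckenhoupt class $A_p$. This class is characterized by the boundedness of the Riesz transforms, but not by (\ref{lap}), because $\Delta u$ is not an arbitrary test function. Estimates for powers outside $A_p$ go back to Nirenberg and Walker \cite{NW} and McOwen \cite{McO}. Metafune, Sobajima and Spina \cite{MSS} found all the powers $|x|^{\alpha p}$ for which (\ref{lap}) holds on $C_c^\infty(\R^N\setminus\{0\})$. In the locally integrable range $\alpha>-N/p$ their condition is $\alpha-N/p'\notin\N_0$. Necessary conditions on a general weight were studied by Cejas and Dur\'an \cite{CD} for the Dirichlet problem in a bounded domain. There the right hand side is arbitrary, and they deduce a local $A_p$ condition.

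The work closest to ours is that of E. Adams. He proved in \cite{A1} that the Hilbert transform is bounded in $L^p(w)$ on the functions whose first $n$ moments vanish if and only if $w=|q|^pv$, with $v\in A_p$ and $q$ a polynomial of degree at most $n$, and he treated the Riesz transforms in \cite{A2}. The use of weights with finitely many zeros, and of Taylor remainders of the kernel at the zeros, comes from this circle of ideas, see also Str\"omberg and Wheeden \cite{SW}. The constraint in (\ref{lap}) is of a different kind: the functions $\Delta u$ are orthogonal to the harmonic polynomials of every degree and, in general, to no other polynomial. To our knowledge no characterization of (\ref{lap}) was available.

We give one, assuming neither absolute continuity, nor doubling, nor any bound on the growth of $\mu$. A measure $\mu\ne0$ satisfies (\ref{lap}) if and only if $d\mu=\Pi^pv\,dx$, where
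\begin{equation}\label{Pi}
\Pi(x)=(1+|x|)^l\prod_{a\in Z}\Big(\frac{|x-a|}{1+|x|}\Big)^{k_a},
\end{equation}
$Z$ is a finite set, $k_a\ge1$ and $l\ge0$ are integers, $v\in A_p$ satisfies the growth condition (\ref{G}) below, and the harmonic polynomials of degree less than $l$ interpolate arbitrary harmonic Taylor polynomials of degree less than $k_a$ at the points $a\in Z$. Thus the position of the zeros matters. For instance, when $N=p=2$ and $a_1,a_2,a_3$ are distinct, the weight
\begin{equation}\label{three}
|x-a_1|^3\,|x-a_2|^3\,|x-a_3|^3\,(1+|x|)^{-4}
\end{equation}
satisfies (\ref{lap}) if and only if the three points are not collinear.

We work with elliptic systems of any order which are non-cancelling in the sense of Van Schaftingen \cite{VS}. This class contains all square systems and the div-curl system. The general result is Theorem \ref{main}, and its explicit form for square systems is Theorem \ref{square}. In Section 6 we show that the characterization is false for every cancelling operator.

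\medskip
{\bf Notation.} $B(a,r)$ is an open ball, $B(r)=B(0,r)$, $\lambda B$ is the ball concentric with $B$ and $\lambda$ times larger, and $S(a,r)=\{r\le|x-a|\le2r\}$. The norm of $L^p(\mu)$ is $\|\cdot\|_\mu$. A weight $v$ is identified with the measure $v\,dx$, and $v'=v^{1-p'}$. We fix $\eta\in C_c^\infty(B(2))$ with $0\le\eta\le1$ and $\eta=1$ near $\ov{B(1)}$, and put $\eta_{a,r}(x)=\eta((x-a)/r)$. We write $J_a^k\psi$ for the Taylor polynomial of $\psi$ at $a$ of degree less than $k$, so that $J_a^0\psi=0$. The product $h\cdot f=\sum h_if_i$ is bilinear, and $\approx$ means comparability up to constants.

\section{Preliminary considerations}

Let $L=\sum_{|\alpha|=m}L_\alpha D^\alpha$, where $m\ge1$, $D^\alpha=\partial^\alpha$ and the $L_\alpha$ are complex $d'\times d$ matrices. We always assume that $L$ is elliptic, that is, $L(\xi)=\sum L_\alpha\xi^\alpha$ is injective for $\xi\in\R^N\setminus\{0\}$. The operator is \emph{non-cancelling} if some vector $e\ne0$ lies in the range of $L(\xi)$ for all such $\xi$, and \emph{cancelling} otherwise. If $d'=d$ any $e\neq0$ will do, and for $Lu=({\rm div}\,u,{\rm curl}\,u)$ we may take $e=(1,0)$. We study the inequality
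\begin{equation}\label{CZ}
\|D^mu\|_\mu\le C\|Lu\|_\mu,\qquad u\in C_c^\infty(\R^N;\C^d).
\end{equation}

Put $L^*(\xi)=\sum L_\alpha^*\xi^\alpha$ and $Q(\xi)=L^*(\xi)L(\xi)$. The scalar operator $\det Q(D)$ is elliptic and homogeneous of order $2md$. By \cite[Theorem 7.1.20]{H} it has a fundamental solution $\Gamma=\Gamma_0+P\log|x|$, where $\Gamma_0$ is smooth away from $0$, $P$ is a polynomial (possibly zero), and both are homogeneous of degree $2md-N$. Let $E={\rm adj}\,Q(D)L^*(D)\Gamma$. Then $E*Lu=u$ for test functions $u$. If $e$ is as above, then $L\,{\rm adj}\,Q\,L^*e=(\det Q)e$, and therefore
\begin{equation}\label{fund}
L(Ee)=\delta_0e .
\end{equation}
The restriction $K$ of $D^mE$ to $\R^N\setminus\{0\}$ is smooth and homogeneous of degree $-N$. The operator $Tf=D^m(E*f)$ is a Fourier multiplier whose symbol is smooth away from $0$ and homogeneous of degree $0$. We have
$$TLu=D^mu,\qquad Tf(x)=\int K(x-y)f(y)\,dy\quad\text{for }x\notin{\rm supp}\,f .$$
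Let $L^t=(-1)^m\sum L_\alpha^tD^\alpha$. These two identities show that the rows of $K(x-\cdot)$ solve $L^t\psi=0$ away from $x$. We denote by $\HH_k$ the space of polynomial solutions of $L^th=0$ of degree less than $k$. If $L^t\psi=0$ near $a$, then $J_a^k\psi\in\HH_k$, by homogeneity.

We use the following facts on weights, see \cite{CF} and \cite[Chapter V]{S2}. By definition $v\in A_p$ if $v(B)^{1/p}v'(B)^{1/p'}\le C|B|$ for all balls. In this case $T$ is bounded in $L^p(v)$ and $v\in A_q$ for some $1<q<p$. Hence $L^p(v)\subset L^{p/q}_{loc}$ and
\begin{equation}\label{upper}
v(B(a,R))\le C(R/r)^{Nq}\,v(B(a,r)),\qquad r\le R .
\end{equation}
A measure $\mu\ne0$ is doubling if $\mu(2B)\le C\mu(B)$ for all balls. Then there are $\sigma,\nu>0$ such that
\begin{equation}\label{doub}
c(r/R)^\nu\le\frac{\mu(B(x,r))}{\mu(B(y,R))}\le C(r/R)^\sigma\qquad\text{if }B(x,r)\subset B(y,R).
\end{equation}
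In particular $\mu$ has full support, infinite mass and no atoms.

\begin{defi}
A weight $w$ belongs to $\W_p$ if $w=\Pi^pv$, where $\Pi$ is as in (\ref{Pi}) with $Z$ possibly empty, $v\in A_p$, and there are $c,\eps>0$ such that
\begin{equation}\label{G}
v(B(a,R))\ge c\,(R/r)^{(N-1)p+\eps}\,v(B(a,r))
\end{equation}
for $a\in Z$, $0<r\le R\le1$ and, when $l\ge1$, also for $a=0$, $1\le r\le R$.
\end{defi}

The threshold $1$ can be replaced by any positive number. The data $Z,k_a,l$ are determined by $w$. Indeed, by (\ref{upper}) and (\ref{G}), for $k\in\N_0$ we have $w(B(a,r))=o(r^{(N+k)p})$ as $r\to0$ exactly when $a\in Z$ and $k<k_a$, and $w(B(r))=o(r^{(N+k)p})$ as $r\to\infty$ exactly when $k\ge l$. Summing over dyadic shells we also get
\begin{equation}\label{int}
\begin{gathered}
|x-a|^{1-N}\in L^p_{loc}(v)\ \text{ for }a\in Z,\qquad (1+|x|)^{-N}\in L^p(v),\\
(1+|x|)^{-1}\in L^{p'}(v')\ \text{ if }l\ge1 .
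\end{gathered}
\end{equation}
For the last assertion, note that $v'(B(r))^{1/p'}\le Cr^Nv(B(r))^{-1/p}\le Cr^{1-\eps/p}$ when $r\ge1$.

We need three elementary lemmas. The second is a version of the classical mean value inequality.

\begin{lem}\label{poles}
Let $F$ be finite and let $U$ be a distribution with $LU=\sum_{a\in F}\Lambda_a$, where $\Lambda_a$ is supported at $a$. If $D^mU=0$ outside $F$, then each $\Lambda_a$ annihilates all the spaces $\HH_k$.
\end{lem}
{\sc Proof.} On the connected set $\R^N\setminus F$, $U$ equals a polynomial $P$ of degree less than $m$. Thus $U-P=\sum U_a$ with $U_a$ supported at $a$. It follows that $\Lambda_a=LU_a$ and $\langle\Lambda_a,h\rangle=\langle U_a,L^th\rangle=0$ for $h\in\HH_k$. \qed

\begin{lem}\label{mean}
If $\mu$ is doubling and $LU=0$ near the closure of $B=B(x_0,\rho)$, then
$$\mu(B)\,|D^mU(x_0)|^p\le C\int_B|D^mU|^p\,d\mu .$$
\end{lem}
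{\sc Proof.} Put $g=D^mU$ and $\delta(x)=\rho-|x-x_0|$, and assume $g(x_0)\ne0$. Let $x_1\in B$ maximize $\delta^\nu|g|^p$ and put $\delta_1=\delta(x_1)$. Then $|g|\le2^{\nu/p}|g(x_1)|$ on $B(x_1,\delta_1/2)$. Since $\det Q(D)g=0$, interior estimates give $|\nabla g|\le C|g(x_1)|/\delta_1$ on $B(x_1,\delta_1/4)$. Hence $|g|\ge|g(x_1)|/2$ on $B(x_1,c\delta_1)$. By (\ref{doub}) the integral is at least $c(\delta_1/\rho)^\nu|g(x_1)|^p\mu(B)\ge c|g(x_0)|^p\mu(B)$. \qed

If $U$ is smooth on $S(a,r)$ and $P$ is its Taylor polynomial of degree less than $m$ at a point of this shell, integration along paths in the shell gives
\begin{equation}\label{poly}
|D^j(U-P)|\le Cr^{m-j}\sup_{S(a,r)}|D^mU|\quad\text{on }S(a,r),\qquad0\le j\le m .
\end{equation}

\begin{lem}\label{cut}
Assume (\ref{CZ}). Let $F$ be finite and $U$ smooth in $\R^N\setminus F$. Suppose that the balls $\ov{B(a,2r)}$, $a\in F$, are disjoint and contained in $B(x_0,R)$, and let $G=B(x_0,R)\setminus\bigcup_a B(a,2r)$. Then, with $C$ depending only on $L$, $p$ and the constant in (\ref{CZ}),
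\begin{align*}
\int_G|D^mU|^pd\mu\le C\Big(\int_G|LU|^pd\mu&+\sum_{a\in F}\mu(B(a,2r))\sup_{S(a,r)}|D^mU|^p\\
&+\mu(B(x_0,2R))\sup_{S(x_0,R)}|D^mU|^p\Big).
\end{align*}
\end{lem}
{\sc Proof.} Choose $P_a$ and $P_\infty$ as in (\ref{poly}) for the shells $S(a,r)$ and $S(x_0,R)$, and set
$$u=\eta_{x_0,R}\,(U-P_\infty)-\sum_{a\in F}\eta_{a,r}\,(U-P_a).$$
On $B(a,r)$ we have $u=P_a-P_\infty$, so $u$ is a test function and $D^mu=0$ there. On $G$ we have $D^mu=D^mU$. On each shell $|Lu|\le C\sup|D^mU|$, by (\ref{poly}). It remains to apply (\ref{CZ}) to $u$. \qed

\section{Necessary conditions}

In this section $L$ is non-cancelling and $\mu\ne0$ is a Radon measure satisfying (\ref{CZ}). Our aim is to prove that $\mu$ is a weight in $\W_p$. We first test (\ref{CZ}) on localized exponential solutions, as is customary for Carleman estimates, and then add up the resulting inequalities.

\begin{prop}\label{doubling}
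The measure $\mu$ is doubling.
\end{prop}
{\sc Proof.} Let $\theta\in\R^N\setminus\{0\}$ and let $\xi\in\R^N$ be independent of $\theta$. The rational function $f(z)=(Q^{-1}L^*)(\xi+z\theta)e$ satisfies $L(\xi+z\theta)f(z)=e$ for real $z$, hence identically. It is not zero, it has no real poles, and it tends to $0$ as $z\to+\infty$. So it has a pole $z_0=s+it$ with $t\ne0$, and the leading Laurent coefficient $b\ne0$ satisfies $L(\xi+z_0\theta)b=0$. The vector $\zeta=(\xi+z_0\theta)/(it)$ has real part $\theta$, and $L(\zeta)b=0$.

Let $\rho|\theta|\ge1$ and $u=\eta_{y,\rho}\exp(\zeta\cdot x)\,b/|b|$. Then $|D^mu|\ge c|\zeta|^m\exp(\theta\cdot x)$ on $B(y,\rho)$, while $|Lu|\le C(\rho|\theta|)^{-1}|\zeta|^m\exp(\theta\cdot x)$ everywhere. Therefore
\begin{equation}\label{exp}
\int_{B(y,\rho)}\exp(p\theta\cdot x)\,d\mu\le\frac{C}{(\rho|\theta|)^p}\int_{B(y,2\rho)}\exp(p\theta\cdot x)\,d\mu ,
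\end{equation}
with $C$ independent of $y,\rho,\theta$.

For $n\ge16$ and $|x|<1$ put $g(x)=(1-|x|)^{n^2}$ and $\rho_x=(1-|x|)/n$. The constants below do not depend on $n$. If $y\in\Sigma=\{1/4\le|y|<1\}$, the vector $\theta=\nabla\log g(y)$ satisfies $\rho_y|\theta|=n$. On $B(y,2\rho_y)$ we have $|x|\ge1/8$ and $|\rho_x-\rho_y|\le\rho_y/8$, so that $|D^2\log g|\le C\rho_y^{-2}$. Hence $g(x)\approx g(y)\exp(\theta\cdot(x-y))$ on this ball, and (\ref{exp}) gives
$$\int_{B(y,\rho_y)}g^p\,d\mu\le Cn^{-p}\int_{B(y,2\rho_y)}g^p\,d\mu .$$
We integrate over $\Sigma$ with respect to $\rho_y^{-N}dy$ and use Fubini's theorem. For $x\in B(1)$, the set of $y$ with $|x-y|<2\rho_y$ has mass at most $C$. For $x\in\Sigma$, the set of $y\in\Sigma$ with $|x-y|<\rho_y$ contains a half of $B(x,\rho_x/2)$, so it has mass at least $c$. Thus
$$\int_\Sigma g^p\,d\mu\le Cn^{-p}\int_{B(1)}g^p\,d\mu .$$
Fixing $n$ with $Cn^{-p}\le1/2$, we obtain
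$$2^{-pn^2}\mu(B(1/2))\le\int_{B(1)}g^p\,d\mu\le2\mu(B(1/4)).$$
All translates and dilates of $\mu$ satisfy (\ref{CZ}) with the same constant, and the statement follows. \qed

Next we attach an integer to every point and to infinity.

\begin{lem}\label{orders}
For every $a\in\R^N$ there are $k_a\in\N_0$ and $c,C,\eps>0$ such that $\phi_a(r)=r^{-k_ap}\mu(B(a,r))$ satisfies
\begin{equation}\label{phi}
c\,(R/r)^{\gamma+\eps}\le\frac{\phi_a(R)}{\phi_a(r)}\le C\,(R/r)^{Np-\eps},\qquad0<r\le R\le1,
\end{equation}
where $\gamma=(N-1)p$ if $k_a\ge1$ and $\gamma=0$ if $k_a=0$. There is $l\in\N_0$ such that the same holds for $\phi_\infty(r)=r^{-lp}\mu(B(r))$ and $1\le r\le R$, with $l$ in place of $k_a$.
\end{lem}
{\sc Proof.} By (\ref{fund}) and Lemma \ref{poles}, $Ke$ does not vanish identically. Being homogeneous of negative degree, it is not a polynomial. So for every $k\in\N_0$ there are a multi-index $\beta$ with $|\beta|=k$ and a ball $B^*\subset\{1<|x|<2\}$ on which $|D^\beta Ke|\ge c$. Put
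$$s_j=2^{-j(N+k)p}\mu(B(a,2^j)),\qquad U(x)=D^\beta E(x-a)e .$$
Away from $a$ we have $LU=0$, and $D^mU$ is homogeneous of degree $-N-k$ in $x-a$. By (\ref{doub}), the integral of $|D^mU|^p$ over $a+2^jB^*$ is at least $cs_j$. Lemma \ref{cut} with $F=\{a\}$, $x_0=a$, $r=2^i$, $R=2^n$ yields
$$\sum_{j=i}^ns_j\le C_k(s_i+s_n)$$
for $n\ge i+2$, and hence for all integers $i\le n$. Lemma \ref{seq} of the Appendix therefore applies to both $(s_{-j})_{j\ge0}$ and $(s_j)_{j\ge0}$.

Let $k_a$ be the least $k$ for which $\sum_{j\ge0}s_{-j}$ diverges. It exists by (\ref{doub}). Lemma \ref{seq} with $k=k_a$ gives the upper bound in (\ref{phi}). The lower bound follows from the same lemma with $k=k_a-1$ if $k_a\ge1$, and from (\ref{doub}) if $k_a=0$. At infinity we argue in the same way, taking $a=0$ and as $l$ the least $k$ for which $\sum_{j\ge0}s_j$ converges. \qed

The following lemma is the main step. It shows that the $A_p$ condition can fail only around finitely many points.

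\begin{lem}\label{pierce}
There are a finite set $Y$ and a constant $M$ such that
\begin{equation}\label{test}
\mu(B)\Big(\frac1{|B|}\int_B\varphi\,dx\Big)^p\le M\int_B\varphi^p\,d\mu,\qquad0\le\varphi\in C_c^\infty(B),
\end{equation}
for every ball $B$ with $\ov{10B}\cap Y=\emptyset$.
\end{lem}
{\sc Proof.} Let $n$ be the dimension of the space of scalar polynomials of degree less than $l$. If $\psi\in C_c^\infty(\R^N)$ is orthogonal to this space, then $U=E*(\psi e)$ satisfies $LU=\psi e$ and, by Taylor's formula, $D^mU=O(|x|^{-N-l})$ at infinity. By Lemma \ref{orders}, $R^{-(N+l)p}\mu(B(2R))\to0$ as $R\to\infty$. Lemma \ref{cut} with $F=\emptyset$ then gives
\begin{equation}\label{mom}
\|D^mU\|_\mu\le C\|\psi\|_\mu .
\end{equation}

Call a ball \emph{bad} if (\ref{test}) fails for some $\varphi$. We claim that, for large $M$, there are no $n+1$ bad balls $B_i=B(x_i,r_i)$ with the $5B_i$ pairwise disjoint. Otherwise, let $\varphi_i$ violate (\ref{test}) on $B_i$, and choose a non-trivial combination $\psi=\sum c_i\varphi_i$ orthogonal to the polynomials of degree less than $l$. Let $U$ be as above and $P$ as in (\ref{poly}) for $S(x_i,2r_i)$. Integrating by parts once, we get
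$$|e|\,\Big|\int_{B_i}\psi\,dx\Big|=\Big|\int\eta_{x_i,2r_i}\,L(U-P)\,dx\Big|\le C|B_i|\sup_{S(x_i,2r_i)}|D^mU| .$$
Since $LU=0$ in $5B_i\setminus B_i$, we may apply Lemma \ref{mean} to the balls of radius $r_i/2$ centred in $S(x_i,2r_i)$. Using also (\ref{doub}) and (\ref{mom}), we obtain
$$M\|\psi\|_\mu^p<\sum_i\mu(B_i)\Big|\frac1{|B_i|}\int_{B_i}\psi\,dx\Big|^p\le C\sum_i\int_{5B_i}|D^mU|^pd\mu\le C_1\|\psi\|_\mu^p ,$$
where $C_1$ does not depend on $M$, the $B_i$ or the $\varphi_i$. This proves the claim with $M=C_1$.

If $n=0$ there are no bad balls, so let $n\ge1$. Given a finite family of bad balls, select one of least radius, say $B_1$, discard all $B$ with $5B\cap5B_1\ne\emptyset$, and repeat. By the claim at most $n$ balls are selected. For every $B$ in the family, $10B$ contains the centre of a selected ball. Consequently the sets
$$\{(z_1,\dots,z_n):\ z_i\in\ov{10B}\text{ for some }i\},\qquad B\text{ bad},$$
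have the finite intersection property. They are closed in the compact space $(\R^N\cup\{\infty\})^n$, so they have a common point. We take as $Y$ the set of its finite coordinates. \qed

We add the origin to $Y$, and we call a ball $B$ \emph{remote} if $\ov{10B}\cap Y=\emptyset$.

\begin{lem}\label{ac}
We have $d\mu=w\,dx$, and $w(B)\,w'(B)^{p-1}\le M|B|^p$ for all remote balls.
\end{lem}
{\sc Proof.} Let $d\mu=w\,dx+d\mu_s$ be the Lebesgue decomposition and let $B$ be remote. By density in $L^p(B,d\mu+dx)$, (\ref{test}) holds for all bounded Borel functions $\varphi\ge0$. Setting $\varphi=0$ on a Lebesgue null set which carries $\mu_s$, we may replace $d\mu$ by $w\,dx$ on its right hand side. The choice $\varphi=1$ gives $\mu(B)\le Mw(B)$.

Let $F\subset\R^N\setminus Y$ be a compact Lebesgue null set and let $O\supset F$ be open. Cover $F$ by finitely many remote balls contained in $O$. Vitali's lemma and doubling give $\mu(F)\le Cw(O)$, hence $\mu(F)=0$. Since $\mu$ has no atoms, $\mu_s=0$. Finally, take $\varphi=(w+\eps)^{1-p'}$, observe that $\varphi^pw\le\varphi$, and let $\eps\to0$. \qed

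\begin{prop}\label{structure}
The weight $w$ belongs to $\W_p$.
\end{prop}
{\sc Proof.} Define $\Pi$ by (\ref{Pi}), with the integers of Lemma \ref{orders} and $Z=\{a\in Y:k_a\ge1\}$, and put $v=w\Pi^{-p}$. The ratio $\sup_B\Pi/\inf_B\Pi$ is uniformly bounded over remote balls, so $v$ satisfies the $A_p$ inequality uniformly on these balls.

Fix $r_0\le1/2$ such that the balls $B(a,4r_0)$, $a\in Y$, are disjoint, and $R_0\ge1$ such that $Y\subset B(R_0/2)$. For $a\in Y$ and $s\le r_0$, the shell $S(a,s)$ is covered by a bounded number of balls of radius $s/100$ centred in it. These balls are remote, their $\mu$-measure is comparable to $\mu(B(a,s))$, and $\Pi\approx s^{k_a}$ on them. Hence
$$v(S(a,s))\approx\phi_a(s),\qquad v'(S(a,s))\le C\big(s^{Np}/\phi_a(s)\big)^{p'-1}.$$
By (\ref{phi}), both right hand sides decay geometrically along the radii $2^{-j}s$. Summing, we find
\begin{equation}\label{balls}
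v(B(a,s))\approx\phi_a(s),\qquad v'(B(a,s))\le C\big(s^{Np}/\phi_a(s)\big)^{p'-1},\qquad s\le r_0 .
\end{equation}
In particular $v$ and $v'$ are locally integrable in $\R^N$.

The same estimates hold on $S(0,s)$ for $s\ge R_0$, with $\phi_\infty$ in place of $\phi_a$. Both $\phi_\infty(s)$ and $s^{Np}/\phi_\infty(s)$ grow geometrically along dyadic radii, and $B(R_0)$ contributes only a constant. So (\ref{balls}) holds for $B(s)$, $s\ge R_0$, with $\phi_\infty$.

Thus the $A_p$ inequality holds uniformly on the balls $B(a,s)$ with $a\in Y$, $s\le r_0$, and on the balls $B(s)$ with $s\ge R_0$. A ball of radius $r$ which is not remote lies in $B(a,11r)$ for some $a\in Y$. If $11r>r_0$, it lies in $B(R_0+11r)$, whose radius is at most $Cr$. Therefore $v\in A_p$. Condition (\ref{G}) follows from (\ref{balls}) and the lower bound in (\ref{phi}). \qed

\section{Characterization of the measures}

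We now estimate $T$ with weights in $\W_p$, starting with a single zero. Put
$$P_{a,k}(x,\cdot)=J_a^kK(x-\cdot),\qquad T_{a,k}f(x)=Tf(x)-\int P_{a,k}(x,y)f(y)\,dy .$$
As in Stein's treatment of power weights \cite{S1}, singular integral theory is used only where $|x-a|\approx|y-a|$.

\begin{lem}\label{one}
Let $v\in A_p$, $k\in\N_0$, and let $G$ be either a ball centred at $a$ or its complement. If $k\ge1$, assume (\ref{G}) for $r\le R\le1$ in the first case and for $1\le r\le R$ in the second. Then
$$\big\||x-a|^k\chi_G\,T_{a,k}f\big\|_v\le C\big\||x-a|^kf\big\|_v$$
for every bounded $f$ with compact support which vanishes outside $G$.
\end{lem}
{\sc Proof.} We may assume that $a=0$ and $k\ge1$. Put
$$G_j=G\cap\{2^j\le|x|<2^{j+1}\},\qquad b_j=\big\||x|^k\chi_{G_j}f\big\|_v,\qquad V_j=v(B(2^{j+1}))^{1/p},$$
considering only those $j$ for which $G_j\ne\emptyset$. H\"older's inequality and the $A_p$ condition give $\int_{G_j}|y|^k|f|\,dy\le C2^{jN}b_j/V_j$.

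Let $x\in G_i$ and $y\in G_j$. If $j\le i-2$, then
$$|K(x-y)-P_{0,k}(x,y)|\le C|y|^k|x|^{-N-k}.$$
If $j\ge i-1$, then $|P_{0,k}(x,y)|\le C|y|^{k-1}|x|^{1-N-k}$, and $|K(x-y)|$ has the same bound if $j\ge i+2$. For $T(\chi_{G_j}f)$ with $|i-j|\le1$ we use the boundedness of $T$ in $L^p(v)$. Altogether
$$\big\||x|^k\chi_{G_i}T_{0,k}f\big\|_v\le C\sum_{j\le i}2^{(j-i)N}\frac{V_i}{V_j}\,b_j+C\sum_{j>i}2^{(j-i)(N-1)}\frac{V_i}{V_j}\,b_j .$$
By (\ref{upper}) and (\ref{G}), this is at most $C\sum_j2^{-\eps|i-j|}b_j$ for some $\eps>0$. We conclude by Young's inequality in $\ell^p$. \qed

Given $w=\Pi^pv\in\W_p$, fix $\rho,R>0$ such that the balls $\ov{B(a,3\rho)}$, $a\in Z$, are disjoint and contained in $B(R)$. Define
$$[f]=\sum_{a\in Z}\sum_h\Big|\int\eta_{a,\rho}\,h\cdot f\,dx\Big|,$$
where $h$ runs through a fixed basis of $\HH_{k_a}$. These finitely many functionals are the only obstruction to (\ref{CZ}).

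\begin{prop}\label{remainder}
If $w\in\W_p$, then $\|D^mu\|_w\le C\big(\|Lu\|_w+[Lu]\big)$ for all test functions $u$.
\end{prop}
{\sc Proof.} Let $f=Lu$ satisfy $\|\Pi f\|_v+[f]\le1$. We have to bound $\|\Pi\,Tf\|_v$. Put $f_a=\eta_{a,\rho}f$ and $g=f-\sum_af_a$. Since $\Pi\ge c$ outside the balls $B(a,\rho)$, we have $\|g\|_v\le C$. Since $v'$ is locally integrable, $\int_{B(R)}(\Pi|f|+|g|)\,dx\le C$.

If $L^t\psi=0$ near $\ov{B(a,2\rho)}$ and $\psi$ is smooth there, then
\begin{equation}\label{psi}
\Big|\int\psi\cdot f_a\,dx\Big|\le C\|\psi\|_{C^{k_a}(\ov{B(a,2\rho)})}.
\end{equation}
Indeed, the contribution of $J_a^{k_a}\psi\in\HH_{k_a}$ is controlled by $[f]$, and $|\psi-J_a^{k_a}\psi|\le C\|\psi\|_{C^{k_a}}\Pi$ on $B(a,2\rho)$.

Consider first the ball $B(2R)$. There $\Pi$ is bounded, and $\|Tg\|_v\le C$. By (\ref{psi}) applied to the rows of $K(x-\cdot)$, we have $|Tf_a|\le C$ outside $B(a,3\rho)$. By (\ref{psi}) applied to the rows of $P_{a,k_a}(x,\cdot)$, we have
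$$\Pi|Tf_a|\le C|x-a|^{k_a}|T_{a,k_a}f_a|+C|x-a|^{1-N}\quad\text{in }B(a,3\rho).$$
Lemma \ref{one} and (\ref{int}) now give $\|\chi_{B(2R)}\Pi\,Tf\|_v\le C$.

Let next $|x|\ge2R$. Since $f=Lu$ is orthogonal to $\HH_l$, we have $Tf=T_{0,l}f$. Outside $B(R)$ we have $\Pi\approx|x|^l$, so Lemma \ref{one} bounds the contribution of $(1-\chi_{B(R)})f$. The rest of $f$ is $\chi_{B(R)}g+\sum f_a$. The rows of $K(x-\cdot)-P_{0,l}(x,\cdot)$ solve $L^t\psi=0$ and are $O(|x|^{-N-l})$ in $C^k(\ov{B(R)})$ for every $k$. Hence (\ref{psi}) gives
$$\Pi\,|T_{0,l}(\chi_{B(R)}f)|\le C|x|^{-N},\qquad|x|\ge2R,$$
and (\ref{int}) completes the proof. \qed

We are ready to prove the main result.

\begin{teo}\label{main}
Let $N\ge2$, $1<p<\infty$, let $L$ be elliptic and non-cancelling, and let $\mu\ne0$ be a Radon measure on $\R^N$. Then (\ref{CZ}) holds if and only if
\begin{itemize}
\item[(i)] $d\mu=w\,dx$ with $w\in\W_p$;
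\item[(ii)] every solution of $LU=0$ in $\R^N\setminus Z$ with $D^mU\in L^p(w)$ is a polynomial of degree less than $m$.
\end{itemize}
\end{teo}
{\sc Proof.} Assume (\ref{CZ}). Then (i) follows from Lemma \ref{ac} and Proposition \ref{structure}. Let $U$ be as in (ii). For $a\in Z$, small $r$ and large $R$, Lemma \ref{mean} gives
\begin{align*}
\mu(B(a,2r))\sup_{S(a,r)}|D^mU|^p&\le C\int_{B(a,3r)}|D^mU|^pd\mu,\\
\mu(B(2R))\sup_{S(0,R)}|D^mU|^p&\le C\int_{|x|\ge R/2}|D^mU|^pd\mu .
\end{align*}
These quantities tend to $0$ as $r\to0$ and $R\to\infty$. By Lemma \ref{cut}, $D^mU=0$ on the connected set $\Omega=\R^N\setminus Z$, which proves (ii).

Conversely, assume (i) and (ii), and suppose that there are test functions with $\|D^mu_n\|_w=1$ and $\|Lu_n\|_w\to0$. Then $(D^mu_n)$ is bounded in $L^s_{loc}(\Omega)$ for some $s>1$. Choose polynomials $P_n$ of degree less than $m$ such that the derivatives of $u_n-P_n$ of order less than $m$ have mean zero on a fixed ball compactly contained in $\Omega$. By Poincar\'e's inequality, $(u_n-P_n)$ is bounded in $W^{m,s}_{loc}(\Omega)$. A subsequence converges weakly to some $U$ with $LU=0$ in $\Omega$ and $D^mU\in L^p(w)$. By (ii), $U$ is a polynomial of degree less than $m$.

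For $h\in\HH_{k_a}$ the function $L^t(\eta_{a,\rho}h)$ has compact support in $\Omega$. Hence, along the subsequence,
$$\int\eta_{a,\rho}h\cdot Lu_n=\int L^t(\eta_{a,\rho}h)\cdot(u_n-P_n)\to\int L^t(\eta_{a,\rho}h)\cdot U=0 .$$
Thus $[Lu_n]\to0$, which contradicts Proposition \ref{remainder}. \qed

The Muckenhoupt class is recovered by imposing the dual estimate as well.

\begin{cor}
Let $L$ be non-cancelling and let $w$ and $w'$ be locally integrable. Then $w\in A_p$ if and only if (\ref{CZ}) holds both in $L^p(w)$ and in $L^{p'}(w')$.
\end{cor}
{\sc Proof.} If $w\in A_p$, then $w'\in A_{p'}$ and both estimates hold. Conversely, the first estimate gives $w=\Pi^pv\in\W_p$. By H\"older's inequality $w(B(a,r))\ge c_ar^{Np}$ for $r\le1$, so $Z=\emptyset$. If $l\ge1$, then $w'$ is integrable by (\ref{int}). This is impossible, because $w'$ is doubling by Proposition \ref{doubling}. Hence $\Pi=1$. \qed

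\section{Square systems and the position of the zeros}

When $d'=d$, condition (ii) reduces to linear algebra. The duality between poles and zeros used here is of the same kind as in the Riemann-Roch theorem of Gromov and Shubin \cite{GS}.

\begin{teo}\label{square}
Let $d'=d$. A Radon measure $\mu\ne0$ satisfies (\ref{CZ}) if and only if $d\mu=w\,dx$ with $w\in\W_p$ and the map
\begin{equation}\label{interp}
\HH_l\longrightarrow\prod_{a\in Z}\HH_{k_a},\qquad h\longmapsto(J_a^{k_a}h)_{a\in Z},
\end{equation}
is surjective.
\end{teo}
{\sc Proof.} By Theorem \ref{main} and Proposition \ref{remainder} we may assume that $w\in\W_p$ and $Z\ne\emptyset$.

Suppose that (\ref{interp}) is surjective, so that $l\ge1$. Given $a\in Z$ and $h\in\HH_{k_a}$, choose $\tilde h\in\HH_l$ with $J_a^{k_a}\tilde h=h$ and $J_b^{k_b}\tilde h=0$ for the other points $b\in Z$. Then $|\eta_{a,\rho}h-\tilde h|\le C\Pi/(1+|x|)$ and $\int\tilde h\cdot Lu=0$. H\"older's inequality and (\ref{int}) give $[Lu]\le C\|Lu\|_w$, and (\ref{CZ}) follows from Proposition \ref{remainder}.

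Conversely, assume (\ref{CZ}) and let $(\lambda_a)_{a\in Z}$ be a linear functional on $\prod\HH_{k_a}$ which vanishes on the range of (\ref{interp}). Extend $\lambda_a$ linearly to all polynomials of degree less than $k_a$. Then $\Lambda_a=\lambda_a\circ J_a^{k_a}$ is a distribution of order less than $k_a$ supported at $a$, and $\Lambda=\sum\Lambda_a$ annihilates $\HH_l$.

Put $U=E*\Lambda$. Since (\ref{fund}) holds for every vector $e$, we have $LU=\Lambda$. Near $a$, $D^mU=O(|x-a|^{1-N-k_a})$. For large $x$, the components of $D^mU(x)$ are obtained by applying $\Lambda$ to the rows of $K(x-\cdot)-P_{0,l}(x,\cdot)$, so $D^mU=O(|x|^{-N-l})$. By (\ref{int}), $D^mU\in L^p(\R^N\setminus Z,w)$. Theorem \ref{main} shows that $D^mU=0$ outside $Z$, and Lemma \ref{poles} gives $\lambda_a=0$ on $\HH_{k_a}$ for every $a$. \qed

For the Laplacian, $\HH_k$ is the space of harmonic polynomials of degree less than $k$, and we obtain the result announced in the Introduction. For products of powers all the conditions are explicit.

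\begin{cor}\label{powers}
Let $F$ be finite, let $\alpha_a,\beta>-N/p$, and
$$w^{1/p}=(1+|x|)^\beta\prod_{a\in F}\Big(\frac{|x-a|}{1+|x|}\Big)^{\alpha_a}.$$
Then $w\in\W_p$ if and only if none of the numbers $\alpha_a-N/p'$, $\beta-N/p'$ belongs to $\N_0$. In this case, denoting by $\kappa(t)$ the number of $k\in\N_0$ with $k<t-N/p'$, we have $l=\kappa(\beta)$, $Z=\{a\in F:\kappa(\alpha_a)\ge1\}$ and $k_a=\kappa(\alpha_a)$.
\end{cor}
{\sc Proof.} For any $\Pi$, the weight $v=w\Pi^{-p}$ has the same form as $w$, with exponents $\alpha_a-k_a$ and $\beta-l$. Such a weight is in $A_p$ if and only if all its exponents lie in $]-N/p,N/p'[$. Condition (\ref{G}) says that the corresponding exponent is larger than $N/p'-1$. Since $N/p'-1>-N/p$, the statement follows. \qed

\begin{os}{\rm
For $w=|x|^{\alpha p}$ the map (\ref{interp}) is the identity, and we find the condition of \cite{MSS} for every square system. For the Cauchy-Riemann operator in the plane, $\HH_k$ consists of the polynomials in $z$ of degree less than $k$. By Hermite interpolation, (\ref{interp}) is then surjective if and only if $\sum k_a\le l$, wherever the zeros are.}
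\end{os}

\begin{os}{\rm
For the weight (\ref{three}) with $N=p=2$ we have $\alpha_{a_j}=3/2$ and $\beta=5/2$, hence $k_{a_j}=1$ and $l=2$. So (\ref{lap}) holds if and only if affine functions take arbitrary values at $a_1,a_2,a_3$, that is, if and only if these points are not collinear. In contrast with $A_p$, the class of weights satisfying (\ref{lap}) is therefore not invariant under diffeomorphisms equal to the identity outside a compact set. It also depends on the operator, since (\ref{three}) never satisfies the estimate for the Cauchy-Riemann operator.}
\end{os}

\begin{os}{\rm
If $N\ge3$, the inequality $\|\nabla u\|_\mu\le C(\|{\rm div}\,u\|_\mu+\|{\rm curl}\,u\|_\mu)$ holds for exactly the same measures as (\ref{lap}). Indeed $\R^N\setminus Z$ is simply connected, so the solutions of the div-curl system there are the gradients of harmonic functions. Condition (ii) of Theorem \ref{main} is thus the same for the two operators.}
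\end{os}

\section{Cancelling operators}

By Corollary \ref{powers}, the weight $|x|^{N(p-1)}$ is not in $\W_p$. The next result therefore shows that Theorem \ref{main} covers all the elliptic operators for which its conclusion is true. The matrices $M$ and $H$ in the proof are taken from \cite{VS} and \cite{BVS}.

\begin{prop}
Inequality (\ref{CZ}) holds with the weight $w=|x|^{N(p-1)}$ if and only if $L$ is cancelling.
\end{prop}
{\sc Proof.} The necessity follows from Theorem \ref{main}. Let $L$ be cancelling and put
$$M(\xi)=\det Q(\xi)\,I-L(\xi)\,{\rm adj}\,Q(\xi)\,L^*(\xi)=\sum_{|\gamma|=2md}M_\gamma\xi^\gamma .$$
For real $\xi\ne0$ the kernel of $M(\xi)$ is the range of $L(\xi)$. Hence $M(D)L=0$ and $\bigcap_\gamma\ker M_\gamma=\{0\}$, so there are matrices $R_\gamma$ with $\sum R_\gamma M_\gamma=I$. Let $P(y)=\sum R_\gamma y^\gamma/\gamma!$ and $H=\sum D^\gamma(\eta P)M_\gamma$. Then $H$ is supported in $B(2)$ and equals $I$ on $B(1)$. Integration by parts and scaling show that $\int H(y/r)f(y)\,dy=0$ for $f=Lu$ and all $r>0$.

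Let $G_j=\{2^j\le|x|<2^{j+1}\}$ and $b_j=\|\chi_{G_j}f\|_w$. Then $\int_{G_j}|f|\le Cb_j$ and $w(G_j)^{1/p}\approx2^{jN}$. For $x\in G_i$ we subtract the vanishing term $K(x)\int H(2^{2-i}y)f(y)\,dy$ from $Tf(x)$. For $y\in G_j$ the resulting kernel is bounded by $C|y||x|^{-N-1}$ if $j\le i-2$, and by $C|y|^{-N}$ if $j\ge i+2$. If $|i-j|\le1$ the kernel is unchanged and we use the boundedness of $T$ in $L^p(dx)$. Thus $\|\chi_{G_i}Tf\|_w\le C\sum_j2^{-|i-j|}b_j$, and (\ref{CZ}) follows. \qed

\appendix
\section*{Appendix}
\setcounter{section}{1}\setcounter{lem}{0}

We prove the dichotomy for sequences needed in Lemma \ref{orders}.

\begin{lem}\label{seq}
Let $t_j>0$ and $M>1$ satisfy $\sum_{j=i}^nt_j\le M(t_i+t_n)$ for $0\le i\le n$. Then there are $C,\eps>0$ such that, for all $i\le n$,
$$t_n\le C2^{-\eps(n-i)}t_i\ \text{ if }\sum t_j<\infty,\qquad t_i\le C2^{-\eps(n-i)}t_n\ \text{ if }\sum t_j=\infty .$$
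\end{lem}
{\sc Proof.} In the first case $t_n\to0$, so $\tau_i=\sum_{j\ge i}t_j\le Mt_i$. Hence $\tau_{i+1}\le(1-1/M)\tau_i$ and $t_n\le\tau_n\le(1-1/M)^{n-i}Mt_i$.

In the second case the hypothesis with $i=0$ gives $t_n\to\infty$, so $\tau_n=\sum_{j\le n}t_j\le M't_n$ for some $M'>1$ and all $n$. Hence $\tau_{n-1}\le(1-1/M')\tau_n$ and $t_i\le\tau_i\le(1-1/M')^{n-i}M't_n$. \qed

\begin{thebibliography}{99}
\bibitem{A1} {\sc E. Adams}, On weighted norm inequalities for the Hilbert transform of functions with moments zero, {\em Trans. Amer. Math. Soc.} {\bf 272} (1982), 487--500.
\bibitem{A2} {\sc E. Adams}, On weighted norm inequalities for the Riesz transforms of functions with vanishing moments, {\em Studia Math.} {\bf 78} (1984), 107--153.
\bibitem{BVS} {\sc P. Bousquet, J. Van Schaftingen}, Hardy-Sobolev inequalities for vector fields and canceling linear differential operators, {\em Indiana Univ. Math. J.} {\bf 63} (2014), 1419--1445.
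\bibitem{CD} {\sc M. E. Cejas, R. G. Dur\'an}, Weighted a priori estimates for elliptic equations, arXiv:1711.00879.
\bibitem{CF} {\sc R. R. Coifman, C. Fefferman}, Weighted norm inequalities for maximal functions and singular integrals, {\em Studia Math.} {\bf 51} (1974), 241--250.
\bibitem{GS} {\sc M. Gromov, M. A. Shubin}, The Riemann-Roch theorem for elliptic operators and solvability of elliptic equations with additional conditions on compact subsets, {\em Invent. Math.} {\bf 117} (1994), 165--180.
\bibitem{H} {\sc L. H\"ormander}, {\em The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{McO} {\sc R. C. McOwen}, The behavior of the Laplacian on weighted Sobolev spaces, {\em Comm. Pure Appl. Math.} {\bf 32} (1979), 783--795.
\bibitem{MSS} {\sc G. Metafune, M. Sobajima, C. Spina}, Weighted Calder\'on-Zygmund and Rellich inequalities in $L^p$, {\em Math. Ann.} {\bf 361} (2015), 313--366.
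\bibitem{NW} {\sc L. Nirenberg, H. F. Walker}, The null spaces of elliptic partial differential operators in $\R^n$, {\em J. Math. Anal. Appl.} {\bf 42} (1973), 271--301.
\bibitem{S1} {\sc E. M. Stein}, Note on singular integrals, {\em Proc. Amer. Math. Soc.} {\bf 8} (1957), 250--254.
\bibitem{S2} {\sc E. M. Stein}, {\em Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{SW} {\sc J.-O. Str\"omberg, R. L. Wheeden}, Fractional integrals on weighted $H^p$ and $L^p$ spaces, {\em Trans. Amer. Math. Soc.} {\bf 287} (1985), 293--321.
\bibitem{VS} {\sc J. Van Schaftingen}, Limiting Sobolev inequalities for vector fields and canceling linear differential operators, {\em J. Eur. Math. Soc.} {\bf 15} (2013), 877--921.
\end{thebibliography}

\end{document}
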